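\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calC}{\mathcal C}
\newcommand{\calI}{\mathcal I}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\iop}{\mathrm i}
\newcommand{\eop}{\mathrm e}
\newcommand{\rmd}{\mathrm d}
\newcommand{\tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Thin Spectra and a Diffusive Upper Bound for the Anderson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

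\begin{document}
\maketitle

\begin{abstract}
We prove that the mean square displacement in the Anderson model on $\bbZ^d$ with uniformly distributed potential is $O(t^{1+\varepsilon})$ for every $\varepsilon>0$, in every dimension and at every positive disorder strength. The proof combines a concavity property of the conductivity, which comes from time-reversal symmetry, with cavities built from periodic operators with thin spectra. For Cauchy disorder, the concavity alone gives the bound $O(t)$ over any stationary background, including limit-periodic Schr\"odinger and lattice Dirac operators. In the plane it also excludes absolutely continuous spectrum over every bounded background.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider operators on $\ell^2(\bbZ^d)$ of the form
\[
H=\Delta+V,\qquad (\Delta u)(x)=\sum_{|y-x|=1}u(y),
\]
with a real stationary potential $V$. The spreading of a wave packet is measured by
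\[
\calM(t)=\bbE\sum_{x\in\bbZ^d}|x|^2\,\bigl|\langle\delta_x,\eop^{-\iop tH}\delta_0\rangle\bigr|^2 .
\]
One always has $\calM(t)\le Ct^2$, and periodic potentials attain this \emph{ballistic} rate.

In one dimension, the behavior of periodic operators is very unstable. Avila \cite{Avila} showed that small perturbations of long period make the spectrum extremely thin. His method was extended to continuum Schr\"odinger operators in \cite{DFL}, and to Dirac and CMV operators by Eichinger, Fillman, Gwaltney and Luki\'c \cite{EFGL}. Sums of such operators have thin spectra in all dimensions \cite{DFG}. These perturbations are carefully designed, and they leave open what a \emph{random} small perturbation does in higher dimensions. For $d\ge3$ it is expected to turn ballistic motion into diffusion, $\calM(t)\sim Dt$. For the uniform distribution, this is Problem~3 in Simon's list \cite{Simon2000}. Our main result is the upper bound in this problem, up to a factor $t^\varepsilon$.

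\begin{theorem}\label{t:uniform}
Let $d\ge1$ and $\lambda>0$, and let the $V_x$ be independent and uniformly distributed in $[-\lambda,\lambda]$. For every $\varepsilon>0$ there is a constant $C$ such that
\[
\calM(t)\le Ct^{1+\varepsilon}\qquad\text{for all }t\ge1 .
\]
\end{theorem}

For the Cauchy distribution there is no loss, and $\Delta$ can be replaced by a general operator. By a \emph{background} we mean a bounded real symmetric operator $H_0$ with $H_0(x,y)=0$ for $|x-y|>1$ and $|H_0(x,y)|\le1$ for $x\ne y$. Periodic and limit-periodic Schr\"odinger operators are examples. So is the staggered lattice Dirac operator, whose hopping terms are periodic signs. These examples become stationary when their hulls are given Haar measure.

\begin{theorem}\label{t:cauchy}
Let $H=H_0+V$, where $H_0$ is a stationary background and the $V_x$ are independent of each other and of $H_0$, with density $\lambda/(\pi(w^2+\lambda^2))$. Then
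\[
\calM(t)\le 90\,d\,t/\lambda\qquad\text{for all }t>0 .
\]
\end{theorem}

\begin{theorem}\label{t:plane}
Let $d=2$, let $H_0$ be any background, and let $V$ be as in Theorem~\ref{t:cauchy}. Almost surely, $H_0+V$ has no absolutely continuous spectrum.
\end{theorem}

To our knowledge, no bound $\calM(t)=O(t^{2-c})$ was previously known at weak disorder for $d\ge2$. At strong disorder and near the spectral edges there is dynamical localization \cite{AM,Graf,AW,Stolz}. Simon \cite{Simon1990} showed that pure point spectrum excludes ballistic motion. At weak disorder, diffusion has been derived up to times that are a negative power of $\lambda$ \cite{ESY,BDH}. It is known for all times when the potential itself fluctuates in time \cite{KS}. Two recent preprints assert that the model of Theorem~\ref{t:uniform} has absolutely continuous spectrum for $d\ge3$ and small $\lambda$ \cite{OAI1}, and pure point spectrum for $d=2$ \cite{OAI2}. We use neither. Given the first, the time average of $\calM$ is at least $ct^{2/d}$ in that regime \cite{Last}. We do not prove a diffusive lower bound, and we do not remove the $\varepsilon$ from Theorem~\ref{t:uniform}.

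The proofs rest on two ideas. The first is to regard the conductivity as a function of a \emph{complex} potential, whose imaginary part absorbs the wave. When the value at a single site varies, the conductivity is a concave function of the diagonal Green function at that site (Lemma~\ref{lem:concave}). This uses that $H$ is real. The sign is the one predicted by the theory of weak localization \cite{AALR}, and its role resembles that of reversibility in \cite{KV}. Lloyd \cite{Lloyd} observed that averaging the Green function over a Cauchy variable replaces that variable by $-\iop\lambda$. Jensen's inequality then bounds the averaged conductivity by that of a uniformly absorbing medium, which gives Theorems~\ref{t:cauchy} and~\ref{t:plane}.

Lloyd's identity fails for bounded distributions. It holds approximately, however, at a site whose self-energy is almost a known real number. The second idea is to create such sites. Thin periodic spectra provide small potentials that trap a state at any prescribed energy. Long pieces of these potentials, which we call cavities, occur in the random potential with positive density. We place absorbers only at their centers, and we show that every wave passing near a cavity is strongly amplified at the center. We can then remove the absorbers gradually, losing an arbitrarily small power of $t$. The one-site estimates that we use are variants of those in \cite{AM,Graf}.

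Section~\ref{sec:prep} contains the concavity formula and the construction of cavities. Theorem~\ref{t:uniform} is proved in Section~\ref{sec:proofs}. Theorems~\ref{t:cauchy} and~\ref{t:plane} are proved in Section~\ref{sec:cauchy}, which needs only Sections~\ref{ss:gen} and~\ref{ss:concave}.

\section{Preparatory Work}\label{sec:prep}

\subsection{Generalities}\label{ss:gen}
For a stationary operator $H$, set
\[
\calC(E,\eta)=\eta^2\sum_x|x|^2\,\bbE\bigl|(H-E-\iop\eta)^{-1}(x,0)\bigr|^2 .
\]
Up to normalization, this is the Kubo conductivity.

\begin{lemma}\label{lem:time}
For $t>0$, we have $\calM(t)\le 7t\int_\bbR\calC(E,1/(2t))\,\rmd E$.
\end{lemma}

\begin{proof}
Let $U_t=\eop^{-\iop tH}$ and let $X_j$ be the position operators. Then $\calM(t)=\sum_j\|[X_j,U_t]\|_2^2$, where $\|O\|_2^2=\bbE\|O\delta_0\|^2$. On covariant operators this is the norm of a trace, so it is invariant under left and right multiplication by $U_s$. The Leibniz rule gives $\calM(t)\le2\calM(s)+2\calM(t-s)$. Hence, with $\eta=1/(2t)$,
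\[
\calM(t)\le\frac4t\int_0^t\calM(s)\,\rmd s\le\frac{4\eop}t\int_0^\infty\eop^{-2\eta s}\calM(s)\,\rmd s=\frac{8\eop t}{\pi}\int\calC(E,\eta)\,\rmd E
\]
by Plancherel's theorem.
\end{proof}

Now let $\Lambda$ be a finite set, $H_0$ a real symmetric matrix on $\Lambda$, and $E\in\bbR$. Let $Z:\Lambda\to\bbC$ satisfy $\Gamma:=-\Im Z>0$. We also allow a complex symmetric matrix $S$ with $\Im S\ge0$, which will represent an exterior region. The matrix
\[
G=(H_0+Z-E-S)^{-1}
\]
is symmetric and satisfies $\Im G\ge G^*\Gamma G$. Therefore $\Gamma^{1/2}G\Gamma^{1/2}$ is a contraction. In particular,
\begin{equation}\label{eq:ward}
\|1_UG1_U\|\le\frac1{\min_U\Gamma}\quad(U\subseteq\Lambda),\qquad\sum_y\Gamma_y|G(x,y)|^2\le\frac1{\Gamma_x}.
\end{equation}
Let $G^x$ be the inverse with the site $x$ deleted, extended by zero. Schur's formula reads
\begin{equation}\label{eq:rankone}
G=G^x+g\,aa^\top,\qquad g=G(x,x)=\frac1{Z_x-\Sigma_x},\qquad a=\frac{G\delta_x}g .
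\end{equation}
Here $G^x$, $a$ and the self-energy $\Sigma_x$ do not depend on $Z_x$, and
\begin{equation}\label{eq:imsigma}
\Im\Sigma_x\ge\sum_{y\ne x}\Gamma_y|a(y)|^2,\qquad\text{with equality if }S=0.
\end{equation}

\begin{lemma}\label{lem:onesite}
Suppose that the $Z_z$, $z\in U$, are independent, that each $\Re Z_z$ has a density bounded by $D$, and that all other entries are fixed. Let $x,z\in U$ and $T,\tau>0$.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\bbP(|G(x,z)|>T)\le CD/T$.
\item $\bbE\sum_{y\ne z}\Gamma_y|G(y,z)|^2\le\pi D$. This also holds conditionally on all entries other than $Z_z$.
\item For fixed vectors $y_1,y_2$, we have $\bbP\bigl(|y_1^\top Gy_2|<\tau|(Gy_1)(z)\,(Gy_2)(z)|\bigr)\le CD\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x=z$, (a) is immediate from \eqref{eq:rankone}. The general case follows from the identity $G(x,z)^2=G(z,z)\bigl(G(x,x)-G^z(x,x)\bigr)$. For (b), the sum is at most $\Im\Sigma_z/|\Re Z_z-\Sigma_z|^2$, whose integral in $\Re Z_z$ is at most $\pi$.

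For (c), put $w=Z_z-\Sigma_z$. If the product $(Gy_1)(z)(Gy_2)(z)$ is nonzero, then by \eqref{eq:rankone} the quotient of $y_1^\top Gy_2$ by it has the form $w(kw+1)$, with $k$ independent of $Z_z$. Its modulus is at least $|w|/2$ if $|kw|\le1/2$, and at least $|w+1/k|/2$ otherwise.
\end{proof}

\subsection{A Concavity Formula}\label{ss:concave}
Let $S=0$ and fix $\phi:\Lambda\to\bbR^n$. Define
\[
s_x=\sum_y\Gamma_y|G(x,y)|^2|\phi_y-\phi_x|^2,\qquad F=\sum_x\Gamma_xs_x .
\]
We write $s_x(\xi)$ for the value of $s_x$ when $Z_x$ is replaced by $\xi$. By \eqref{eq:rankone}, $s_x=|g|^2Q$ with $Q$ independent of $Z_x$.

Let $K_j=[H_0,\phi^{(j)}]$, where $\phi^{(j)}$ are the components of $\phi$. These matrices are real and antisymmetric. The matrix $A=\Im G=G^*\Gamma G=G\Gamma G^*$ is real, and $0\le A\le\Gamma^{-1}$. Since $[\phi^{(j)},G]=GK_jG$, we have
\begin{equation}\label{eq:trace}
F=\sum_j\tr(K_jAK_j^\top A)\le\sum_{x,y}\frac{H_0(x,y)^2|\phi_x-\phi_y|^2}{\Gamma_x\Gamma_y},\qquad Q=\sum_j(K_ja)^*A(K_ja).
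\end{equation}

\begin{lemma}\label{lem:concave}
As a function of $Z_x$,
\begin{equation}\label{eq:concave}
F=F^x+\Im(bg)-k|g|^2,\qquad k\ge0,\quad|b|\le2Q,
\end{equation}
where $F^x$, $b$ and $k$ do not depend on $Z_x$. If $Z_x$ is replaced by a random value, and $F'$, $g'$ are the resulting quantities, then
\begin{equation}\label{eq:replace}
\bbE F'\le F+2Q\,|\bbE g'-g| .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $n=1$. Write $A=A^x+O$, where $A^x=\Im G^x\ge0$ and $O=(g\,aa^\top-\bar g\,\bar aa^*)/2\iop$. Since $K$ is real and antisymmetric,
\[
a^\top Ka=0,\qquad a^\top K^\top\bar a=a^*Ka\in\iop\bbR .
\]
Expanding \eqref{eq:trace} therefore gives
\[
F=\tr(KA^xK^\top A^x)+2\Im\bigl(g\,(Ka)^\top A^x(Ka)\bigr)-\tfrac12|g|^2|a^*Ka|^2 .
\]
Also $(Ka)^*O(Ka)=0$, so $Q=(Ka)^*A^x(Ka)$. The Cauchy--Schwarz inequality gives $|b|\le2Q$.

Thus $F$ is concave in $g$ and lies below its tangent plane:
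\[
F'\le F+2\Im\bigl((g'-g)(Ka)^\top A(Ka)\bigr).
\]
Take expectations and use $|(Ka)^\top A(Ka)|\le Q$.
\end{proof}

We will apply this to a compactly supported substitute for the Cauchy distribution.

\begin{lemma}\label{lem:nu}
Let $w_0\in\bbR$ and $0<\kappa\le\delta$. There is a probability density $\nu$ on $[w_0-2\delta,w_0+2\delta]$, equal to $(4\delta^2-(w-w_0)^2)^{1/2}$ times a smooth function, such that for $\Im\Sigma>0$,
\[
\left|\int\frac{\nu(w)\,\rmd w}{w-\Sigma}-\frac1{w_0-\iop\kappa-\Sigma}\right|\le\frac{C\kappa\min(1,|\Sigma-w_0|/\delta)}{|w_0-\iop\kappa-\Sigma|^2}.
\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
By scaling, let $w_0=0$ and $\delta=1$. Let $m$ be the Stieltjes transform of the semicircle law on $[-2,2]$. Then $\Sigma=-m-1/m$, $|m|\le1$, and $|m-\iop|\le C\min(1,|\Sigma|)$. The Herglotz function $-1/(\Sigma+\kappa m)$ is the Stieltjes transform of a probability measure. We have
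\[
|\Sigma+\kappa m|=|1+(1-\kappa)m^2|/|m|\ge\kappa,\qquad|\Sigma+\kappa m|\ge|\Sigma|-\kappa .
\]
Hence the measure has a density $\nu$ of the stated form, and $|\Sigma+\kappa m|\ge|\Sigma+\iop\kappa|/3$. The difference to be estimated equals $\kappa(m-\iop)/((\Sigma+\kappa m)(\Sigma+\iop\kappa))$.
\end{proof}

\subsection{Cavities from Thin Spectra}
We use the following consequence of Avila's construction \cite[Section~3]{Avila}. Its Dirac and CMV counterparts are \cite[Lemmas~3.1 and~4.1]{EFGL}.
\begin{quote}
For every $\theta>0$ there are arbitrarily large $n$ and $n$-periodic potentials $v:\bbZ\to[-\theta,\theta]$ such that $\sigma(\Delta+v)$ has Lebesgue measure at most $\eop^{-\sqrt n}$.
\end{quote}
For $\alpha\in(0,\infty)^d$, write $|x|_\alpha=\sum_j\alpha_j|x_j|$.

\begin{lemma}\label{lem:cavity}
Let $|E|<2d+\lambda$. There are $V^*:\bbZ^d\to\bbR$ with $\|V^*\|_\infty<\lambda$, a vector $\alpha\in(0,\infty)^d$, and a real solution of $(\Delta+V^*-E)\psi=0$ with $\psi(0)=1$, such that:
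\begin{enumerate}[label={\rm(\alph*)}]
\item $|\psi(x)|\le C\eop^{-|x|_\alpha}$, and for every $x$ there is $x'$ with $\|x-x'\|_\infty\le1$ and $|\psi(x')|\ge c\,\eop^{-|x|_\alpha}$;
\item the restriction of $\Delta+V^*-E$ to $\ell^2(\bbZ^d\setminus\{0\})$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E=de_*+w$ with $|e_*|\le2$ and $|w|<\lambda$. Choose $\theta>0$ with $|w|+5d\theta<\lambda$, and take $v$ as above with $n$ large. Let $\sigma_0=\sigma(\Delta+v)$, a union of $n$ bands.

By comparison with the free operator, the density of states of $\Delta+v$ gives $[e_*-2\theta,e_*+2\theta]$ a mass bounded below independently of $n$. After translating $v$, the spectral measure of $\delta_0$ therefore gives mass at least $c/n$ to a band meeting this interval. Let $m(e)=(\Delta+v-e)^{-1}(0,0)$. At points $e\notin\sigma_0$ within distance $n^{-3}$ of this band, $m'(e)\ge cn^5$. There are at most $n+1$ gaps, so the inequality $|m(e)|\le1/\theta$ holds only on a subset of measure $O(n^{-4})$ of these points. We obtain a set $\mathcal G\subseteq[e_*-3\theta,e_*+3\theta]\setminus\sigma_0$ of measure at least $n^{-3}$ on which $|m|>1/\theta$.

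Choose $e_1,\dots,e_d$ independently and uniformly in $\mathcal G$. Put $v_j=v-m(e_j)^{-1}\delta_0$ and $H_j=\Delta+v_j$. Outside $\sigma_0$, the spectrum of $H_j$ consists of the solutions of $m(e)=m(e_j)$. There is at most one in each gap, and $e_j$ is one of them. We claim that, with positive probability, the equation
\begin{equation}\label{eq:sum}
\sum_j\mu_j=\sum_je_j,\qquad\mu_j\in\sigma(H_j),
\end{equation}
has only the solution $\mu_j=e_j$.

Suppose first that some $\mu_j$ lies in $\sigma_0$. Given the other $e_i$, this forces $e_j$ into a union of at most $(2n+1)^d$ intervals of length at most $d\eop^{-\sqrt n}$. The probability of that tends to zero. Otherwise each $\mu_j$ is an analytic function of $e_j$ on an interval. If $\mu_j\ne e_j$, then $\mu_j-e_j$ is not constant, since $m$ tends to zero at infinity and so cannot be periodic. By Fubini's theorem, this case has probability zero. The claim follows.

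Let $V^*(x)=\sum_jv_j(x_j)+E-\sum_je_j$. Then $\|V^*\|_\infty<\lambda$, and $E$ is an isolated simple eigenvalue of $\Delta+V^*$. The eigenfunction is
\[
\psi(x)=\prod_j\frac{(\Delta+v-e_j)^{-1}(x_j,0)}{m(e_j)} .
\]
On each half-line, each factor is a decaying Floquet solution. It cannot be small, relative to its exponential envelope, at two consecutive sites. This gives (a), with $\alpha_j$ the Lyapunov exponent at $e_j$.

The operator in (b) is self-adjoint and Fredholm. If $u$ is in its kernel, then $u(0)=0$ and $(\Delta+V^*-E)u=k\delta_0$ for some $k$. Pairing with $\psi$ gives $k=0$. So $u$ is a multiple of $\psi$, and hence $u=0$.
\end{proof}

\section{Proof of the Main Result}\label{sec:proofs}

\subsection{Reduction to a Fixed Energy}
Throughout this section, $V$ is as in Theorem~\ref{t:uniform}. The theorem rests on the following estimate.

\begin{lemma}\label{lem:key}
Let $|E_0|<2d+\lambda$ and $\varepsilon>0$. There is $C$ such that $\calC(E,\eta)\le C\eta^{-\varepsilon}$ for all $E$ in a neighborhood of $E_0$ and all $0<\eta\le1$.
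\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:uniform}]
By Lemma~\ref{lem:time}, it suffices to show that $\int\calC(E,\eta)\,\rmd E\le C\eta^{-\varepsilon}$ for $\eta\le1/2$.

Localization at the spectral edges (see \cite[Sections~5 and~7]{Stolz} or \cite{AW}) provides $\theta_0,c>0$ such that
\[
\eta\,\bbE|(H-E-\iop\eta)^{-1}(x,0)|^2\le C\eop^{-c|x|}\qquad\text{for }2d+\lambda-\theta_0\le|E|\le2d+\lambda .
\]
So $\calC$ is bounded at these energies. The range $|E|\le2d+\lambda-\theta_0$ is covered by Lemma~\ref{lem:key} and compactness.

Finally, let $A=\Im(H-E-\iop\eta)^{-1}$. The trace formula in \eqref{eq:trace}, taken per unit volume, gives $\calC\le4d\,\eta^{-1}\bbE A(0,0)$. The density of states is bounded, by Wegner's estimate, and is supported in $[-2d-\lambda,2d+\lambda]$. Hence the integral of $\bbE A(0,0)$ over $|E|>2d+\lambda$ is $O(\eta\log(1/\eta))$.
\end{proof}

\subsection{Absorbing Cavities}\label{ss:model}
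Take $V^*,\psi,\alpha$ from Lemma~\ref{lem:cavity} at the energy $E_0$. For $E$ near $E_0$, replace $V^*$ by $V^*+E-E_0$. All constants below are uniform in such $E$. Put $w_0=V^*(0)$, and fix $\delta>0$ with $|w_0|+2\delta<\lambda$.

We work on the torus $\Lambda=(\bbZ/N\bbZ)^d$ with $N$ large, and take $H_0=\Delta$ and
\[
\phi_x=\frac N{2\pi}\bigl(\eop^{2\pi\iop x_j/N}\bigr)_{j=1}^d\in\bbC^d=\bbR^{2d}.
\]
Then $|\phi_x-\phi_y|$ depends only on $x-y$, is at most the distance from $x$ to $y$, and tends to $|x-y|$ as $N\to\infty$.

We introduce a small constant $\rho>0$, a large parameter $\ell$, and a small parameter $p>0$, chosen in this order. The letter $P$ denotes any bound of the form $C\ell^C$. Constants $C_\ell$ may depend on $\ell$ in any way, but not on $p$. Constants $C_*$ may also depend on $p$. None of them depends on $N$ or on the parameters $\eta,q,\gamma$ below. Set
\[
r=(\log\ell)^2,\qquad\kappa=\eop^{-3\ell/2},\qquad B^\circ=\{x:|x|_\alpha\le\ell\}.
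\]
We use the following sets.
\begin{itemize}
\item $B$ is $B^\circ$ together with its neighbors, and $B^+$ is $B$ together with its neighbors.
\item $\partial B=B\setminus B^\circ$, and $\calP$ is $\partial B$ together with its neighbors in $B$.
\item $\calL=\{x\in B:|x|_\alpha>\ell-r\}$ is an outer layer of $B$, which contains $\calP$.
\item $R$ is a cube of side $C\ell$ containing every $x$ for which $x+B$ meets $B^+$.
\end{itemize}

Choose \emph{pairwise disjoint} intervals $I_z\subset(-\lambda,\lambda)$ for $z\in B\setminus\{0\}$ as follows. If $z\notin\calL$, then $I_z$ has length $\eop^{-3\ell}$ and lies within $\eop^{-2\ell}$ of $V^*(z)$. If $z\in\calL$, then $I_z$ has length $\ell^{-d-1}$ and lies within $\rho$ of $V^*(z)$. This is possible because $|B|\le C\ell^d$. Let $\chi_z$ be the tent function of height one supported on $I_z$. The \emph{cavity law} is the law under which the $V_z$, $z\in B\setminus\{0\}$, are independent with densities proportional to $\chi_z$.

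With $\nu$ from Lemma~\ref{lem:nu}, define
\[
\pi_x=p\,\nu(V_x)\prod_{z\in B\setminus\{0\}}\chi_z(V_{x+z}).
\]
We take $p$ so small that $|R|\sup\pi_x\le1/4$. We call $x+B$ the \emph{box} of $x$. Two boxes with distinct centers that intersect have a common site other than their centers. Since the $I_z$ are disjoint, we obtain:
\begin{equation}\label{eq:exclusion}
\text{if }\prod\nolimits_z\chi_z(V_{x+z})>0,\text{ then }\pi_{x'}=0\text{ for every }x'\ne x\text{ whose box meets that of }x.
\end{equation}

Let $q\in[0,1]$. Given $V$, declare each site $x$ \emph{open} with probability $q\pi_x$, independently, and \emph{closed} otherwise. Let
\[
h(w)=|w^2-\lambda^2|\,|(w-w_0)^2-4\delta^2|\qquad(|w|\le\lambda).
\]
Let $\eta>0$ and $\gamma\ge0$ satisfy $\eta+\gamma\|h\|_\infty\le\eop^{-2\ell}$. Define
\[
Z_x=\begin{cases}\zeta:=w_0-\iop\kappa-\iop\eta,&x\text{ open},\\ V_x-\iop\gamma h(V_x)-\iop\eta,&x\text{ closed}.\end{cases}
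\]
The law of $Z$ is translation invariant, and $Z_x$ determines whether $x$ is open. For $q=\gamma=0$ we recover the Anderson model at the energy $E+\iop\eta$.

Let $\calN$ be the event that no site of $R$ is open. Let $\calN_U$ be the event that no site of $R\setminus U$ is open. Relative to the law of $V$, a configuration has weight $\prod_{\rm open}q\pi_x\prod_{\rm closed}(1-q\pi_x)$. This formula and \eqref{eq:exclusion} give the following three properties.

\begin{enumerate}[label={\rm(P\arabic*)}]
\item Given $Z$ off $x$, the site $x$ is open with probability at most $C_\ell\,p$. On the event that it is closed, $V_x$ has a density $f\le C_\ell$, and $fh$ has Lipschitz constant at most $C_\ell$.

Indeed, if $x$ lies in the box of another open site $x'$, then $x$ is closed and $f$ is proportional to $\chi_{x-x'}$. Otherwise $f$ is proportional to $\prod(1-q\pi_{x'})\in[3/4,1]$, the product being over the boxes that contain $x$. The square-root singularities of $\nu$ lie at zeros of $h$.

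\item Let $U$ be $B$ or $B^+$. Given $Z$ off $U$, on $\calN_U$, the density of $V|_U$ relative to the uniform law lies in $[3/4,4/3]$. Moreover, with conditional probability at least $3/4$, no site of $U$ is open.

\item Let $m_0=\bbE\pi_0$. Under the probability measure $m_0^{-1}\pi_0\,\rmd\bbP$, the objects $V_0$, $V|_{B\setminus\{0\}}$ and $Z|_{\Lambda\setminus B}$ are independent. The first has density $\nu$. The second has the cavity law, and all sites of $B\setminus\{0\}$ are closed. The law of the third has density at most $4/3$ relative to its law under $\bbP$, and at least $1$ on $\calN_B$.

Indeed, the two weights of a configuration outside $B$ differ only through the factors of those sites outside $B$ whose boxes meet $B$. Under the new measure these sites are closed and have factor $1$.
\end{enumerate}

Define
\[
I=\bbE\,s_0(-\iop),\qquad J=\bbE\,[\pi_0\,s_0(\zeta)].
\]
The next proposition expresses the amplification at the center of a cavity. It is proved in Section~\ref{ss:amp}.

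\begin{prop}\label{prop:amp}
If $\ell$ is large enough and $p$ is small enough, then for all $q,\gamma,\eta$ as above,
\[
\bbE\,[\pi_0\,s_0(-\iop)]\le\eop^{-\ell/2}J+C_*,\qquad I\le C_*(J+1).
\]
\end{prop}

\subsection{Proof of Lemma~\ref{lem:key}}
Let $\Phi(q,\gamma)=|\Lambda|^{-1}\bbE F=\bbE[\Gamma_0s_0]$. Keeping only the event that $0$ is open, we get
\begin{equation}\label{eq:share}
\Phi(q,\gamma)\ge q\kappa J .
\end{equation}
We will show that $\Phi(0,0)\le C\eta^{-5\varepsilon}$ for small $\eta$, uniformly in $N$. Letting $N\to\infty$ and using Fatou's lemma then gives the same bound for $\calC(E,\eta)$. This suffices, because $\varepsilon$ is arbitrary and $\calC\le C\eta^{-2}$ always holds.

\medskip
\textbf{Step 1: Removing the absorbers at open sites.} Let $\gamma=0$. Differentiating the product weights and using translation invariance, we find
\[
-\partial_q\Phi=\bbE\bigl[\pi_0\bigl(F|_{Z_0=V_0-\iop\eta}-F|_{Z_0=\zeta}\bigr)\bigr].
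\]
By (P3), we may first average over $V_0$ with density $\nu$. Put $\Sigma=\Sigma_0+\iop\eta$. Then \eqref{eq:replace} and Lemma~\ref{lem:nu} give
\begin{equation}\label{eq:dq}
-\partial_q\Phi\le C\kappa\,\bbE\bigl[\pi_0\,s_0(\zeta)\min(1,|\Sigma-w_0|/\delta)\bigr].
\end{equation}
Let $\vartheta\in(0,1)$. Where $|\Sigma-w_0|>\vartheta\delta$, we have $|{-\iop}-\Sigma_0|\le C_\vartheta|\zeta-\Sigma_0|$, and so $s_0(\zeta)\le C_\vartheta^2s_0(-\iop)$. Proposition~\ref{prop:amp} now gives
\[
-\partial_q\Phi\le C\bigl(\vartheta+C_\vartheta^2\eop^{-\ell/2}\bigr)\kappa J+C_* .
\]
Choose $\vartheta$ and then $\ell$ so that the coefficient of $\kappa J$ is at most $\varepsilon$, and then fix $p$. By \eqref{eq:share}, $-\partial_q\Phi\le\varepsilon\Phi/q+C_*$. Hence
\[
\Phi(q,0)\le q^{-\varepsilon}\bigl(\Phi(1,0)+C_*\bigr).
\]
By \eqref{eq:trace}, we always have $s_0\le C\eta^{-3}$. So \eqref{eq:dq} also gives $\Phi(0,0)\le\Phi(\eta^3,0)+C_*$. Therefore
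\begin{equation}\label{eq:step1}
\Phi(0,0)\le C_*\,\eta^{-3\varepsilon}\bigl(\Phi(1,0)+1\bigr).
\end{equation}

\medskip
\textbf{Step 2: Removing the absorption at closed sites.} Let $q=1$. The derivative $\partial_\gamma F$ is a sum of contributions from the closed sites. Consider one site $x$, condition on $Z$ off $x$, and let $f$ be as in (P1). Write
\[
g(w)=\bigl(w-\iop\gamma h(w)-\iop\eta-\Sigma_x\bigr)^{-1}.
\]
For fixed $\Sigma_x$, we have $\partial_\gamma g=\iop hg^2$ and $\partial_\gamma|g|^2\le0$. By \eqref{eq:concave}, the averaged contribution of $x$ is at least $-2Q\,|\int fhg^2\,\rmd w|$.

Now $\partial_wg=-(1-\iop\gamma h')g^2$. The function $fh/(1-\iop\gamma h')$ is Lipschitz and vanishes at $\pm\lambda$, because $h'$ jumps only where $h=0$. Integration by parts gives
\[
\Bigl|\int fhg^2\,\rmd w\Bigr|\le C_\ell\int_{-\lambda}^\lambda|g|\,\rmd w\le C_\ell\log(1/\eta).
\]
For large $|\Sigma_x|$, the left side is also at most $C|\Sigma_x|^{-2}$. Since $s_x(-\iop)=Q/|\iop+\Sigma_x|^2$, the contribution of $x$ is at least $-C_\ell\log(1/\eta)\,s_x(-\iop)$. Sum over $x$, and use Proposition~\ref{prop:amp} and \eqref{eq:share}:
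\[
-\partial_\gamma\Phi\le C_\ell\log(1/\eta)\,I\le C_*\log(1/\eta)\,(\Phi+1).
\]
Choose $\gamma_0>0$ with $C_*\gamma_0\le\varepsilon$ and $\gamma_0\|h\|_\infty\le\eop^{-2\ell}/2$. For $\eta\le\eop^{-2\ell}/2$, we obtain
\[
\Phi(1,0)+1\le\eta^{-\varepsilon}\bigl(\Phi(1,\gamma_0)+1\bigr).
\]

At $\gamma=\gamma_0$, we have $\Gamma_x^{-1}\le\kappa^{-1}+(\eta+\gamma_0h(V_x))^{-1}$. These upper bounds are independent for different $x$. Each has expectation $O(\log(1/\eta))$, since the zeros of $h$ are simple. By \eqref{eq:trace}, $\Phi(1,\gamma_0)=O(\log^2(1/\eta))$. Together with \eqref{eq:step1}, this proves the lemma.\qed

\subsection{Estimates in a Single Box}
Let $S$ be a symmetric matrix supported on $\partial B\times\partial B$ with $\Im S\ge0$, and let $y$ be a vector supported on $\partial B$. On $\ell^2(B)$, set
\[
L=\Delta+Z-E-S,\qquad u=L^{-1}y,\qquad v=(\Delta-\iop-E-S)^{-1}y .
\]
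Note that $v$ does not depend on $Z$, and $\|v\|\le\|y\|$. In this subsection $S$ and $y$ are fixed, and all sites of $B\setminus\{0\}$ are closed.

\begin{lemma}\label{lem:upper}
Let $Z_0=-\iop$. If $V|_{B\setminus\{0\}}$ has either the uniform law or the cavity law, then $\bbE|u(0)|^2\le P\|v\|^2$.
\end{lemma}

\begin{proof}
Restricting the equation for $v$ to $\partial B$ gives $y=L(1_{\partial B}v)+f$, where
\[
f=1_{\partial B}\Delta1_{B^\circ}v-1_{B^\circ}\Delta1_{\partial B}v-(Z+\iop)1_{\partial B}v .
\]
Thus $f$ is supported on $\calP$, $\|f\|\le C\|v\|$, and $u(0)=\sum_{z\in\calP}L^{-1}(0,z)f(z)$. Since $\Gamma_0=1$, Lemma~\ref{lem:onesite}(b) gives $\bbE|L^{-1}(0,z)|^2\le P$ for $z\in\calP$.
\end{proof}

\begin{lemma}\label{lem:lower}
Fix $C_1$. Let $\rho$ be small and $\ell$ large, and suppose that $\|S\|\le\ell^{C_1}$. If $Z_0=\zeta$ and $V|_{B\setminus\{0\}}$ has the cavity law, then $\bbE|u(0)|^2\ge\eop^{3\ell/4}\|v\|^2$.
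\end{lemma}

\begin{proof}
Let $L'$ be $L$ with the site $0$ deleted, and let $G'=L'^{-1}$. Let $\omega$ be the indicator function of the neighbors of $0$. Put $a=-G'\omega$ and $u'=G'y$. By \eqref{eq:rankone},
\begin{equation}\label{eq:u0}
u(0)=-\frac{\omega^\top G'y}{\zeta-E+\omega^\top a}.
\end{equation}
We will show that the denominator is at most $3\kappa$ in modulus, while the numerator is not much smaller than $\eop^{-\ell}\|y\|$.

\medskip
\textbf{Step 1: A good event.} Call $z'\in B^\circ$ \emph{regular} if its lattice distance to $B\setminus\calL$ is at least $3$. We claim that the following hold simultaneously with probability at least $1/2$:
\begin{align}
|G'(x,z)|&\le P&&(x,z\in\calL),\label{eq:good1}\\
|y_1^\top G'y|&\ge\eop^{-r}|(G'y_1)(z)|\,|u'(z)|&&(z\in\calL,\ y_1=\omega\text{ or }y_1=\delta_x,\ x\in\calL),\label{eq:good2}\\
|G'(z,z')|&\ge\eop^{-Cr}&&(z'\text{ regular},\ |z-z'|=1).\label{eq:good3}
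\end{align}
The densities on $\calL$ are at most $P$, and $P\eop^{-r}\to0$. So \eqref{eq:good1} and \eqref{eq:good2} hold with probability tending to one, by Lemma~\ref{lem:onesite}(a),(c) and a union bound.

For \eqref{eq:good3}, let $U$ consist of $z'$ and its neighbors, and let $L''$ be $L'$ with $U$ deleted. By Cramer's rule, $G'(z,z')\det L'$ is a polynomial in the $2d-1$ variables $Z_x$, $x\in U\setminus\{z,z'\}$, affine in each. Once these sites are deleted, $z'$ is connected only to $z$. Hence the coefficient of the product of all the variables is $\pm\det L''$.

An affine function $k_0+k_1Z_x$ has modulus at least $\eop^{-r}|k_1|$, except with probability $P\eop^{-r}$. Applying this to one variable at a time, we get
\[
|G'(z,z')|\ge\eop^{-Cr}|\det L''/\det L'|
\]
except with probability $P\eop^{-r}$. The quotient $\det L'/\det L''$ is the determinant of the Schur complement of $L'$ onto $U$. This complement involves only entries of $L''^{-1}$ between sites of $\calL$. By Lemma~\ref{lem:onesite}(a), its norm is at most $P$ for all regular $z'$, with probability tending to one. This proves the claim. We now work on this event.

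\medskip
\textbf{Step 2: The function $a$ is close to $\psi$.} Put $W=Z-V^*$ on $B\setminus\{0\}$. Then $|W|\le2\rho$ on $\calL$, and $|W|\le2\eop^{-2\ell}$ elsewhere. Let $D$ be the restriction of $\Delta+V^*+1_{B^\circ}W-E$ to $\ell^2(\bbZ^d\setminus\{0\})$. For small $\rho$, Lemma~\ref{lem:cavity}(b) and the Combes--Thomas estimate give $|D^{-1}(x,z)|\le C\eop^{-c|x-z|}$, with constants independent of $\rho$. For any $\xi$ on $B\setminus\{0\}$,
\begin{equation}\label{eq:interior}
1_{B^\circ}\xi=D^{-1}(1_{B^\circ}L'\xi+f),\qquad\operatorname{supp}f\subseteq\calP,\quad\|f\|_\infty\le C\max_\calP|\xi| .
\end{equation}
Apply this to $\xi=G'\delta_z$ with $z\in\calP$, and use \eqref{eq:good1}. It follows that these columns of $G'$ have norm at most $P$. By symmetry, so do the corresponding rows. A second application of \eqref{eq:interior} gives $\|G'\|\le P$.

Let $\beta=L'\psi+\omega$, with $\psi$ restricted to $B\setminus\{0\}$. Then $\beta=W\psi$ on $B^\circ$, and $|\beta|\le P\eop^{-\ell}$ on $\partial B$. Moreover, $a-\psi=-G'\beta$. By Lemma~\ref{lem:cavity}(a),
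\[
|\beta|\le C\rho\,\eop^{r-\ell}\text{ on }B^\circ,\qquad\|\beta\|+\|a-\psi\|\le P\eop^{r-\ell},\qquad|\psi^\top\beta|\le P\eop^{2r-2\ell}.
\]
The equation for $\psi$ at $0$ reads $w_0-E+\omega^\top\psi=0$. Also $\omega^\top(a-\psi)=a^\top\beta$. Hence
\begin{equation}\label{eq:denominator}
|\zeta-E+\omega^\top a|\le\kappa+\eta+P\eop^{2r-2\ell}\le3\kappa .
\end{equation}
If $z\in B^\circ$ has distance at least $cr$ from $\partial B$, then \eqref{eq:interior} with $\xi=a-\psi$ gives
\begin{equation}\label{eq:close}
|a(z)-\psi(z)|\le\bigl(C\rho+P\eop^{-cr}\bigr)\eop^{r-\ell}.
\end{equation}

\medskip
\textbf{Step 3: The wave enters the cavity.} The equation $L'u'=y$ on $\partial B$ involves $u'$ only on $\calP$, with coefficients at most $P$. So there is $z_0\in\calP$ with $|u'(z_0)|\ge\|y\|/P$.

Move from $z_0$ into $B^\circ$, and then toward the origin until $|x|_\alpha=\ell-r+O(1)$, stopping a bounded distance before leaving $\calL$. By Lemma~\ref{lem:cavity}(a), a bounded number of further steps leads to a site where $\psi$ is large. We obtain a lattice path $z_0,z_1,\dots,z_k$ such that $k\le Cr$, the sites $z_1,\dots,z_k$ are regular, and $|\psi(z_k)|\ge c\,\eop^{r-\ell}$. Here $c$ does not depend on $\rho$. For small $\rho$ and large $\ell$, \eqref{eq:close} gives $|a(z_k)|\ge\eop^{-\ell}$.

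By \eqref{eq:good2} and \eqref{eq:good3}, $|u'(z_{j+1})|\ge\eop^{-Cr}|u'(z_j)|$ for each $j$. One more use of \eqref{eq:good2}, with $y_1=\omega$ and $z=z_k$, yields
\[
|\omega^\top G'y|\ge\eop^{-\ell-Cr^2}\|y\| .
\]
By \eqref{eq:u0} and \eqref{eq:denominator}, $|u(0)|^2\ge\eop^{\ell-Cr^2}\|v\|^2$ on the good event. Since $r^2=o(\ell)$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:amp}}\label{ss:amp}
For $U\subseteq R$, let $G_U$ be the Green function with $Z$ replaced by $-\iop$ on $U$. Define
\[
\calI(U)=\sum_{y\notin R}\Gamma_y|\phi_y-\phi_0|^2\sum_{x\in U}|G_U(x,y)|^2 .
\]
This depends only on $Z$ off $U$. All inequalities for $\calI$ below are proved for each $y\notin R$ and then summed. By \eqref{eq:ward} and translation invariance,
\begin{equation}\label{eq:stationary}
s_0(-\iop)\le\calI(\{0\})+C_\ell,\qquad\bbE\,\calI(\{z\})\le2I+C_\ell\quad(z\in R).
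\end{equation}
Note that $I$ is finite, since $\eta>0$.

Eliminating $\Lambda\setminus B$ by Schur's formula produces an exterior term $S$ on $\partial B$. It also turns each source $\delta_y$, $y\notin R$, into a source on $\partial B$. Both depend only on $Z$ off $B$. We are thus in the setting of the previous subsection, with $v=G_B(\cdot,y)|_B$. Set
\[
X=\bbE\,\calI(B),\qquad Y=\bbE\,[\calI(B);\ \calN,\ \|S\|\le T],
\]
where $T$ is a power of $\ell$ chosen below. We will show that
\begin{equation}\label{eq:XY}
X\le PI+C_\ell,\qquad I\le PY+C_\ell .
\end{equation}

\medskip
\textbf{Step 1: Comparison with single sites.} The resolvent identity and \eqref{eq:ward} give
\[
\|G_U(\cdot,y)\|_{\ell^2(U)}\le C\|G(\cdot,y)\|_{\ell^2(U)},\qquad|G(z,y)|\le(1+C|G(z,z)|)\,|G_{\{z\}}(z,y)| .
\]
Hence $\calI(U)\le CT'^2\sum_{z\in U}\calI(\{z\})$ whenever $T'\ge1$ and $|G(z,z)|\le T'$ for all $z\in U$.

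Given $Z$ off $U$, this event has probability at least $1/2$ with $T'=C_\ell$. This follows from (P1) and \eqref{eq:rankone}, as $|G(z,z)|\le1/\kappa$ at an open site. If $U\in\{B,B^+\}$ and $\calN_U$ holds, then by (P2) we may take $T'=P$. Since $\calI(U)$ is determined by the conditioning, \eqref{eq:stationary} gives
\begin{equation}\label{eq:compare}
\bbE\,\calI(U)\le C_\ell(I+1)\quad(U\subseteq R),\qquad\bbE\,[\calI(U);\calN_U]\le PI+C_\ell\quad(U=B,B^+).
\end{equation}

\medskip
\textbf{Step 2: Nearby open sites are negligible.} If $x\in R$ is open, then $\Gamma_x\ge\kappa$. The resolvent identity and \eqref{eq:ward} then give $\calI(U)\le C_\ell\,\calI(U\cup\{x\})$. The right side does not depend on $Z_x$. By (P1), \eqref{eq:compare} and a union bound over $x$,
\begin{equation}\label{eq:nearby}
\bbE\,[\calI(U);\calN^c]\le p\,C_\ell(I+1)\qquad(U\subseteq R).
\end{equation}
For small $p$, this and \eqref{eq:compare} give the first inequality in \eqref{eq:XY}.

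Lemma~\ref{lem:upper} and (P2) give $\bbE[\calI(\{0\});\calN]\le PX$. With \eqref{eq:stationary} and \eqref{eq:nearby}, we obtain
\begin{equation}\label{eq:IX}
I\le PX+p\,C_\ell(I+1)+C_\ell .
\end{equation}

\medskip
\textbf{Step 3: Large exterior terms are negligible.} We claim that, for large $T$,
\begin{equation}\label{eq:tame}
\bbE\,[\calI(B);\ \calN,\ \|S\|>T]\le PT^{-1/4}\,\bbE\,[\calI(B^+);\calN_{B^+}].
\end{equation}
Condition on $Z$ off $B^+$. By (P2), at the cost of a constant factor we may assume that the sites of $B^+\setminus B$ are closed, with independent uniform potentials. The resolvent identity gives
\[
\|G_B(\cdot,y)\|_{\ell^2(B)}\le C\Bigl(1+\sum_{z\in B^+\setminus B}\|G_B(\cdot,z)\|_{\ell^2(B)}\Bigr)\|G_{B^+}(\cdot,y)\|_{\ell^2(B^+)} .
\]
The entries of $S$ are sums of boundedly many entries of the Green function of $\Lambda\setminus B$, taken between sites of $B^+\setminus B$. So $\bbP(\|S\|>T)\le P/T$ by Lemma~\ref{lem:onesite}(a). It remains to show that, for each $z\in B^+\setminus B$,
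\begin{equation}\label{eq:tame2}
\bbE\bigl[\|G_B(\cdot,z)\|_{\ell^2(B)}^2;\ \|S\|>T\bigr]\le PT^{-1/4}.
\end{equation}

Apply \eqref{eq:rankone} at the site $z$, once to $G_B$ and once to the Green function of $\Lambda\setminus B$. This gives
\[
G_B(\cdot,z)|_B=\frac\xi{Z_z-\Sigma},\qquad S=S^z+\frac{\xi'\xi'^\top}{Z_z-\Sigma'} .
\]
Here $S^z$ is the exterior term with $z$ deleted, and $\xi,\xi',\Sigma,\Sigma',S^z$ do not depend on $Z_z$. By \eqref{eq:imsigma}, $\Im\Sigma\ge\|\xi\|^2$. The vector $\xi$ is the restriction to $B$ of the solution with the value $1$ prescribed at $z$. Eliminating the remaining exterior sites shows that $(\Delta-\iop-E-S^z)\xi=-\xi'$ on $B$.

The event $\|S^z\|>T^{1/4}$ does not depend on $Z_z$ and has probability at most $PT^{-1/4}$. By Lemma~\ref{lem:onesite}(b), its contribution to \eqref{eq:tame2} is at most $PT^{-1/4}$.

On the complementary event, $\|\xi'\|\le CT^{1/4}\|\xi\|$. The inequality $\|S\|>T$ then confines $V_z$ to an interval of length at most
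\[
4\|\xi'\|^2/T\le C\|\xi\|^2T^{-1/2}.
\]
The integrand in \eqref{eq:tame2} is at most $\|\xi\|^{-2}$ (and vanishes if $\xi=0$). So this event contributes at most $CT^{-1/2}$. This proves \eqref{eq:tame2} and \eqref{eq:tame}.

\medskip
\textbf{Step 4: Conclusion.} By \eqref{eq:compare}, \eqref{eq:nearby} and \eqref{eq:tame},
\[
X\le Y+PT^{-1/4}(I+C_\ell)+p\,C_\ell(I+1).
\]
Insert this into \eqref{eq:IX}. Take $T=\ell^{C_1}$ with $C_1$ large, and then take $p$ small. The terms containing $I$ on the right are then at most $I/2$ in total, and the second inequality in \eqref{eq:XY} follows.

Finally, combine (P3) with Lemma~\ref{lem:upper} and with Lemma~\ref{lem:lower}:
\[
\bbE\,[\pi_0\,s_0(-\iop)]\le m_0(PX+C_\ell),\qquad J\ge m_0\,\eop^{3\ell/4}\,Y .
\]
Since $P\le\eop^{\ell/4}$ for large $\ell$, both assertions of the proposition follow from \eqref{eq:XY}.\qed

\section{The Cauchy Setting}\label{sec:cauchy}

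For Cauchy disorder the error term in \eqref{eq:replace} vanishes, so no cavities are needed.

\begin{lemma}\label{lem:drude}
In the setting of Section~\ref{ss:concave}, let $U\subseteq\Lambda$ and let $Z_x=V_x-\iop\eta$ for $x\in U$, where the $V_x$ are independent with density $\lambda/(\pi(w^2+\lambda^2))$. Keep the other entries of $Z$ fixed. Then $\bbE F$ is at most the value of $F$ obtained by setting $Z_x=-\iop(\lambda+\eta)$ for all $x\in U$.
\end{lemma}

\begin{proof}
For $\Im\Sigma\ge0$, the residue theorem gives
\[
\bbE\,\frac1{V_x-\iop\eta-\Sigma}=\frac1{-\iop(\lambda+\eta)-\Sigma}.
\]
By \eqref{eq:replace}, replacing the value $-\iop(\lambda+\eta)$ at $x$ by $V_x-\iop\eta$ does not increase $F$ on average, whatever the other entries are. Apply this to the sites of $U$ one at a time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cauchy}]
Restrict $H$ to a cube $\Lambda$, condition on $H_0$, and take $\phi_x=x$ and $U=\Lambda$. Then $\|K_j\|\le2$. The matrix $A_0=\Im(H_0-E-\iop(\lambda+\eta))^{-1}$ satisfies $0\le A_0\le1/\lambda$. By Lemma~\ref{lem:drude} and \eqref{eq:trace},
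\[
\int\bbE F\,\rmd E\le\frac{4d}\lambda\int\tr A_0\,\rmd E=\frac{4\pi d}\lambda|\Lambda| .
\]
Here $F=\eta^2\sum_{x,y\in\Lambda}|x-y|^2|G(x,y)|^2$. Divide by $|\Lambda|$ and let $\Lambda$ increase to $\bbZ^d$. Stationarity, strong resolvent convergence and Fatou's lemma give $\int\calC(E,\eta)\,\rmd E\le4\pi d/\lambda$. Now apply Lemma~\ref{lem:time}, noting that $28\pi<90$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
We use a logarithmic cutoff, as in arguments of Mermin--Wagner type. For large $n$, let
\[
\phi_x=\max\Bigl(0,\,1-\frac{\log(1+|x|)}{\log n}\Bigr).
\]
Since $d=2$, we have $\sum_{|x-y|=1}|\phi_x-\phi_y|^2\le C/\log n$.

In a large cube, take $Z_0=-\iop$ and $Z_x=V_x-\iop\eta$ for $x\ne0$. Lemma~\ref{lem:drude} and \eqref{eq:trace} give $\bbE F\le C/\log n$. Keep only the terms of $F$ with $x=0$ and $|y|>n$, and pass to infinite volume. In the notation of \eqref{eq:rankone}, which together with \eqref{eq:imsigma} remains valid on $\bbZ^2$, this gives
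\[
\bbE\,\frac{\Im\Sigma_0-\eta\sum_{0<|y|\le n}|a(y)|^2}{|\iop+\Sigma_0|^2}\le\frac C{\log n},
\]
and the numerator is nonnegative.

The quantities $\Sigma_0$ and $a(y)$ are expressed through finitely many entries of the resolvent of $H$ with the site $0$ deleted. They therefore have finite limits as $\eta\downarrow0$, for almost every pair $(E,V)$. Apply Fatou's lemma as $\eta\downarrow0$, and then let $n\to\infty$. We conclude that $\Im\Sigma_0=0$ in the limit, for almost every $(E,V)$.

Thus, almost surely, the Herglotz function $(H-E-\iop\eta)^{-1}(0,0)=(V_0-\iop\eta-\Sigma_0)^{-1}$ has real boundary values almost everywhere. The spectral measure of $\delta_0$ is then singular. The same argument applies at every site.
\end{proof}

\end{document}
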